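\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bR}{{\bar R}}
\newcommand{\bl}{{\bar\ell}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Stable mixing local limit theorem for fast-slow systems\\ under H\"ormander's condition}
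\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain a mixing local limit theorem for the slow variable of a deterministic fast-slow system whose homogenised limit is a stochastic differential equation driven by stable noise. The forcing is a H\"older observable of a map modelled by a Young tower, the slow dimension is arbitrary, and the vector fields need only satisfy H\"ormander's bracket condition. For generic periodic vector fields, the theorem holds at every polynomial scale with no aperiodicity assumption.

Convergence to the transition density holds in $L^1$, and becomes uniform when long laminar phases are discarded. We give conditions under which it is uniform with nothing discarded, and show that this can fail in every dimension $d\ge2$. Examples include intermittent maps and billiards with flat cusps. The diffusive regime is covered by the same proof.
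\end{abstract}

\tableofcontents

\section{Introduction}

Local limit theorems for Birkhoff sums of chaotic dynamical systems have a long history, both in the diffusive regime~\cite{DN20,Gouezel05,RE83} and in the superdiffusive regime~\cite{AD01,SV07}. Recently, Melbourne, P\`ene \& Terhesiu~\cite{MPT} proved a multivariate stable \emph{mixing local limit theorem (MLLT)} for intermittent maps and flows. These results describe transport in a homogeneous medium, and their proofs use translation invariance to treat each frequency by a single twisted transfer operator.

In an inhomogeneous medium, the Birkhoff sum is replaced by a fast-slow system
\begin{equation}\label{eq:fs}
x_{t+1}=x_t+n^{-1}b_0(x_t)+a_n^{-1}b(x_t)\,v(T^ty),\qquad 0\le t<n.
\end{equation}
Here $T:M\to M$ preserves a probability measure $\mu_M$, and $v:M\to\R^m$ has mean zero. Throughout, $b_0:\R^d\to\R^d$ and $b:\R^d\to\R^{d\times m}$ are smooth and bounded with all their derivatives, and $x_0\in\R^d$ is fixed. We write $X_n=x_n$ for the final position, which is a random variable on $(M,\mu_M)$.

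The theory of deterministic homogenisation shows that $X_n$ converges in distribution to the solution at time $1$ of a stochastic differential equation. The driving noise is Brownian in~\cite{CFKMZ22,Dolgopyat04,KM16} and stable in~\cite{CFKM20,CKM24,GM13}. Much less is known locally. De Simoi \& Liverani~\cite{DL18} proved a local limit theorem on the shorter time scale of averaging, with smooth expanding fast dynamics. For Markov chains approximating stochastic differential equations, there are local limit theorems in the elliptic~\cite{KM00,Kulik08}, stable~\cite{KMe11} and hypoelliptic~\cite{Rey24} cases. These use independent noise with an absolutely continuous component, and a H\"older observable of a deterministic system provides neither property.

In this paper, we prove the MLLT for~\eqref{eq:fs}. To our knowledge, it is the first local limit theorem for superdiffusive homogenisation. The following examples indicate its scope; the details are in Section~\ref{sec:app}.

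\begin{example}\label{ex:PM}
Let $\alpha\in(1,2)$, $a_n=n^{1/\alpha}$, and consider the intermittent map of $M=[0,1]$ studied in~\cite{CFKM20,MPT}:
\begin{equation}\label{eq:PM}
Ty=\begin{cases} y(1+3^{1/\alpha}y^{1/\alpha}), & y\in[0,\frac13),\\
3y-1, & y\in[\frac13,\frac23),\\
1-(1-y)(1+3^{1/\alpha}(1-y)^{1/\alpha}), & y\in[\frac23,1].\end{cases}
\end{equation}
Let $\mu_M$ be the absolutely continuous invariant probability measure. Suppose that $v$ is H\"older with $v(0),v(1)\neq0$, and set $V_i=b\,v(i)$ for $i=0,1$. By~\cite{CFKM20}, $X_n$ converges in distribution to $X(1)$, where
\begin{equation}\label{eq:Marcus}
dX=b_0(X)\,dt+V_0(X)\diamond dW^0+V_1(X)\diamond dW^1,\qquad X(0)=x_0.
\end{equation}
This is a Marcus equation, driven by independent centred $\alpha$-stable processes with positive jumps.

We say that $V_0,V_1$ are of \emph{type $(j,s)$} if their iterated Lie brackets of lengths $j,\dots,s$ span $\R^d$ at each point, uniformly in the point. (The brackets of length $1$ are the fields themselves.) Thus $j=1$ is the uniform H\"ormander condition and $s=1$ is ellipticity. A \emph{laminar phase} is a time interval between successive visits to $[\frac13,\frac23]$.

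\begin{thm}\label{thm:PM}
Suppose that $V_0,V_1$ are of type $(j,s)$. Let $r_n\to0$ with $r_na_n^j\to\infty$. If $v$ is aperiodic, then $r_n=1/a_n$ is also allowed. Let $A,B\subset M$ be intervals and let $K\subset\R^d$ be bounded with $|\partial K|=0$. Define
\[
P_n(z)=r_n^{-d}\mu_M\big(y\in A\cap T^{-n}B:\,X_n(y)\in z+r_nK\big),\qquad \varkappa=\mu_M(A)\mu_M(B)|K|.
\]
Then $X(1)$ has a lower semicontinuous density $g$ with the following properties.
\begin{itemize}
\item[(a)] $P_n\to\varkappa g$ in $L^1(\R^d)$, and $\liminf_{n\to\infty}P_n(z)\ge\varkappa g(z)$ for every $z\in\R^d$.
\item[(b)] Let $\Lambda>0$ and discard the orbits with a laminar phase longer than $\Lambda a_n$ within $[0,n)$. Then $P_n\to\varkappa g_\Lambda$ uniformly on $\R^d$. The functions $g_\Lambda$ are smooth and increase to $g$ as $\Lambda\to\infty$.
\item[(c)] Suppose that $B$ is bounded away from $0$ and $1$, and that $s=1$. If $d=1$, then $P_n\to\varkappa g$ uniformly. The same holds for $d<\alpha^2$ provided that $b_0$ and $Db$ have compact support and $\inf_x e_i\cdot V_i(x)>0$ for some $e_0,e_1\in\R^d$.
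\end{itemize}
\end{thm}

The scale $r_n=1/a_n$ is that of a single step. At this scale, with $b$ constant and $b_0=0$, part~(c) is the stable MLLT of~\cite{MPT} for the map~\eqref{eq:PM}, with aperiodicity expressed in terms of periodic orbits.
\end{example}

\begin{example}\label{ex:generic}
A generic pair of periodic vector fields on $\R^d$ is of type $(j,j+2d-1)$ for every $j$. Then Theorem~\ref{thm:PM}(a,b) holds with $r_n=n^{-\gamma}$ for \emph{every} $\gamma>0$, with no aperiodicity or Diophantine condition on $v$. Moreover, two neutral fixed points suffice in every dimension, whereas the additive theory of~\cite{MPT} uses at least $d+1$. An explicit pair with this property is
\begin{equation}\label{eq:fields}
V_0(x)=-(\sin x^1,\dots,\sin x^d),\qquad V_1(x)=(1,2,\dots,d).
\end{equation}
For this pair, with $b_0=0$ and $d\ge2$, the density $g$ is unbounded. Hence the truncation in Theorem~\ref{thm:PM}(b) cannot be dropped in general.
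\end{example}

\begin{example}\label{ex:hyp}
The abstract result, Theorem~\ref{thm:main}, covers invertible systems, and requires neither a first return structure nor exponential contraction along stable leaves. It gives the MLLT in $L^1$ when $T$ is a dispersing billiard with a flat cusp, where the limit equation is typically not of Marcus type~\cite{CKM24}. In the diffusive regime with rapidly decaying return times, for instance for Sinai billiards, it gives the uniform MLLT in all dimensions without truncation.
\end{example}

The proof establishes decay of the Fourier transform of $X_n$ without transfer operators. We resample short pieces of the itinerary while keeping their durations fixed. This expresses $X_n$, up to a negligible error, as a composition of independent diffeomorphisms close to the identity. A function whose $L^2$ norm is barely reduced by averaging over such a diffeomorphism is almost invariant under certain commutators. These commutators move points along Lie brackets, so the function cannot oscillate at high frequency.

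The use of commutators of flows to transfer regularity goes back to H\"ormander~\cite{Hormander67}. Related ideas appear in local limit theorems for random walks on Lie groups~\cite{BB23,Varju15}. Removing large jumps to get a smooth density is standard for jump processes, see for example~\cite{Zhang14}. Kulik~\cite{Kulik08} proved a local limit theorem for Markov chains after discarding a small event.

We note the following limitations.
\begin{itemize}
\item[(i)] Time is discrete. The resampling preserves durations exactly, and this has no immediate analogue for flows.
\item[(ii)] The abstract theorem allows the normalisation $(n\log n)^{1/2}$, but we do not verify its hypotheses for~\eqref{eq:PM} with $\alpha=2$.
\item[(iii)] The fast dynamics does not depend on the slow variable, and brackets with the drift $b_0$ are not used.
\end{itemize}

In Section~\ref{sec:abs}, we state the abstract MLLT and reduce it to a Fourier estimate. Section~\ref{sec:prel} collects facts about compositions of diffeomorphisms. The Fourier estimate is proved in Section~\ref{sec:F}, and Section~\ref{sec:app} treats the examples.

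\paragraph{Notation}
Both $a\ll a'$ and $a=O(a')$ mean that $|a|\le Ca'$ for a constant $C$. Constants $c,C>0$ may change from line to line, but never depend on $n$ or on the frequency $\xi$. The $C^k$ norm is $\|\cdot\|_k$ and the norm of $L^2(\R^d)$ is $|\cdot|_2$. The Lebesgue measure of $K$ is $|K|$. For a finite measure $\lambda$, set $\hat\lambda(\xi)=\int e^{i\xi\cdot x}\,d\lambda(x)$. Our sign convention for brackets is $[V,W]=DV\,W-DW\,V$.

\section{Abstract mixing local limit theorem for fast-slow systems}\label{sec:abs}

\subsection{Abstract setting and hypotheses}

Let $\cA$ be an at most countable alphabet and let $F$ be the shift on $Y=\cA^\Z$. Let $\mu$ be the natural extension of the invariant measure of a full-branch Gibbs-Markov map with alphabet $\cA$. For a word $w$ of length $|w|$, let $[w]=\{y:y_0\cdots y_{|w|-1}=w\}$ and $\mu(w)=\mu([w])$. For a set of words $\cW$, let $\mu(\cW)=\sum_{w\in\cW}\mu(w)$. By bounded distortion, there exists $\theta\in(0,1)$ such that
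\begin{equation}\label{eq:gibbs}
\Big|\log\frac{\mu(uwu')\,\mu(w)}{\mu(uw)\,\mu(wu')}\Big|\le C\theta^{|w|}\quad\text{for all words $u,w,u'$.}
\end{equation}
Taking $w$ empty shows that conditioning on symbols to one side of a site changes probabilities on the other side by at most a constant factor.

Let $R:\cA\to\Z^+$ satisfy $\bR=\int R(y_0)\,d\mu<\infty$ and $\gcd R(\cA)=1$. Form the Young tower
\[
\Delta=\{(y,\tau)\in Y\times\Z:0\le\tau<R(y_0)\},\qquad \PP=(\mu\times\text{counting})/\bR.
\]
The tower map $f(y,\tau)=(y,\tau+1)$, where $(y,R(y_0))$ is identified with $(Fy,0)$, is invertible and mixing~\cite{Young99}. We identify $Y$ with the base $\{\tau=0\}$.

Let $v:\Delta\to\R^m$ be bounded with $\E v=0$, and suppose that
\begin{equation}\label{eq:holder}
|v(y,\tau)-v(y',\tau)|\le C\theta^D\quad\text{if $D\ge1$ and $y_i=y'_i$ for all $|i|<D$.}
\end{equation}
Write $v_n=\sum_{t<n}v\circ f^t$. Fix $\alpha\in(1,2]$ and an increasing sequence $a_n\ge1$ that is regularly varying with index $1/\alpha$. We consider~\eqref{eq:fs} with $(f,\Delta,\PP)$ as the fast system, and denote the map $x_t\mapsto x_{t'}$ by $\Phi_{t,t'}$.

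Let $\omega\in\Delta$ and write $f^n\omega=(y,\tau)$. For $i\ge0$, let $I_i$ be the set of times in $[0,n)$ spent in the column corresponding to $y_{-i}$. So $I_0,I_1,\dots$ are the excursions from the base, numbered backwards from time $n$ and cut off at times $0$ and $n$. Let $\varrho_i=\#I_i$ and $R_n^*=\max_i\varrho_i$.

Fix $p\in[2,3)$. For a finite sequence of vectors $z=(z_t)$ and an interval $I$ of indices, let
\[
Z_I=\sum_{t\in I}z_t,\qquad Z^{(2)}_I=\sum_{t<t'\text{ in }I}z_t\otimes z_{t'},\qquad \langle z\rangle_I=\max\big\{|Z_I|,\,|2Z^{(2)}_I|^{1/2}\big\}.
\]
Define the rough $p$-variation $\tn z=\max(\sum_I\langle z\rangle_I^p)^{1/p}$, where the maximum is over partitions into intervals. We abbreviate $\tn v_\ell=\tn{(v\circ f^t)_{0\le t<\ell}}$.

We assume the following.
\begin{description}
\item[(H1) Limit law.] $a_n^{-1}v_n$ converges in distribution, and the support of the limit is a linear subspace $E\subset\R^m$.
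\item[(H2) Tightness.] The sequence $a_n^{-1}\tn v_n$ is tight.
\item[(H3) Tails.] $\mu(R>a_n)\ll1/n$.
\item[(H4) Homogenisation.] $X_n$ converges in distribution to a random vector $X$.
\item[(H5) Brackets.] There exist $e_1,\dots,e_{m'}\in E$, integers $1\le j\le s$, and $c>0$ with the following property. For all $x,\xi\in\R^d$, some iterated bracket $V$ of the fields $be_1,\dots,be_{m'}$ with length in $[j,s]$ satisfies $|\xi\cdot V(x)|\ge c|\xi|$.
\end{description}
The next condition is assumed only where stated.
\begin{description}
\item[(T) Tame excursions.] For each $k\ge1$, the $k$th derivatives of $\Phi_{t,t'}^{\pm1}$ are bounded uniformly over $\omega\in\Delta$, large $n$, and intervals $[t,t')$ contained in a single $I_i$.
\end{description}

By Potter's bounds and (H3), for every $\beta\in(1,\alpha)$,
\begin{gather}
(n/\ell)^{1/3}\ll a_n/a_\ell\ll(n/\ell)^{1/\beta}\quad\text{for $1\le\ell\le n$},\label{eq:potter}\\
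\mu(R>\lambda a_n)\ll\lambda^{-\beta}/n\quad\text{for $n\ge1$ and $\lambda$ bounded away from $0$}.\label{eq:tail}
\end{gather}

\begin{defn}
The observable $v$ is \emph{aperiodic} if for each $\eta\in\R^m\setminus\{0\}$ there exist $\ell\ge1$ and fixed points $\omega,\omega'$ of $f^\ell$ such that $\eta\cdot(v_\ell(\omega)-v_\ell(\omega'))\notin2\pi\Z$.

A positive sequence $r_n\to0$ is \emph{admissible} if either $r_na_n^j\to\infty$, or $v$ is aperiodic and $\inf_nr_na_n>0$.

A subset of $\Delta$ has \emph{finite depth} if membership depends only on $\tau$ and on $y_{-D},\dots,y_D$ for some fixed $D$. It is \emph{thin} if it meets a uniformly bounded number of levels over each one-symbol cylinder.
\end{defn}

Aperiodicity is typical. It holds as soon as $m+2$ periodic orbits have sums whose differences generate a dense subgroup of $\R^m$.

Given $A,B\subset\Delta$ and a bounded set $K\subset\R^d$ with $|\partial K|=0$, let $\varkappa=\PP(A)\PP(B)|K|$ and
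\[
P_n(z)=r_n^{-d}\,\PP\big(\omega\in A\cap f^{-n}B:\,X_n(\omega)\in z+r_nK\big).
\]
Define $P_n^\Lambda(z)$ in the same way with the extra constraint $R_n^*\le\Lambda a_n$.

\begin{thm}[MLLT for $X_n$]\label{thm:main}
Assume (H1)--(H5) and let $r_n$ be admissible.
\begin{itemize}
\item[(a)] $X$ has a density $g$, and $P_n\to\varkappa g$ in $L^1(\R^d)$ for all measurable $A,B$.
\end{itemize}
Suppose in addition that $\PP(\partial A)=\PP(\partial B)=0$.
\begin{itemize}
\item[(b)] Suppose that $(X_n,R_n^*/a_n)\to_d(X,R^*)$, and let $\Lambda>0$ be a continuity point of $R^*$. Then the law of $X$ restricted to $\{R^*\le\Lambda\}$ has a smooth bounded density $g_\Lambda$, and $P_n^\Lambda\to\varkappa g_\Lambda$ uniformly on $\R^d$.
\item[(c)] In each of the following cases, $g$ is bounded and continuous, and $P_n\to\varkappa g$ uniformly on $\R^d$:
\begin{itemize}
\item[(i)] $B$ is thin and $d=s=1$;
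\item[(ii)] $B$ is thin, (T) holds, $s=1$ and $d<\alpha^2$;
\item[(iii)] $\PP(R_n^*>a_n)=o(r_n^d)$.
\end{itemize}
\end{itemize}
\end{thm}

The main work lies in the next result.

\begin{thm}[Fourier decay]\label{thm:F}
Assume (H1)--(H3) and (H5), and let $r_n$ be admissible. Let $A,B$ have finite depth and set $S_n=A\cap f^{-n}B$. Let $q\ge1$, $\Lambda>0$, $\beta\in(1,\alpha)$. Then for $n\ge1$ and $1\le|\xi|\le1/r_n$,
\begin{itemize}
\item[(a)] $\E\big(1_{S_n}1_{\{R_n^*\le\Lambda a_n\}}e^{i\xi\cdot X_n}\big)\ll|\xi|^{-q}$;
\item[(b)] $\E\big(1_{S_n}e^{i\xi\cdot X_n}\big)\ll|\xi|^{-\beta/s}$ if $B$ is thin;
\item[(c)] $\E\big(1_{S_n}e^{i\xi\cdot X_n}\big)\ll|\xi|^{-q}+n^{1-\beta}|\xi|^{-\beta/s}$ if $B$ is thin and (T) holds.
\end{itemize}
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main} assuming Fourier decay}

The first lemma follows Gou\"ezel's argument in~\cite{Gouezel20}.

\begin{lemma}\label{lem:mix}
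Let $\zeta_n:\Delta\to\R$ be uniformly bounded with $\zeta_n\circ f-\zeta_n\to0$ in probability. Then $\E(\zeta_n1_{A\cap f^{-n}B})-\PP(A)\PP(B)\,\E\zeta_n\to0$ for all measurable $A,B$.
\end{lemma}

\begin{proof}
Let $\psi_n=1_{A\cap f^{-n}B}-\PP(A)\PP(B)$. For each fixed $D$, invariance of $\PP$ gives
\[
\E(\zeta_n\psi_n)=\E\Big(\zeta_n\,D^{-1}\sum_{i<D}\psi_n\circ f^i\Big)+o(1).
\]
By mixing, $\E(\psi_n\,\psi_n\circ f^i)$ converges as $n\to\infty$ to $\PP(A\cap f^{-i}A)\PP(B\cap f^{-i}B)-\PP(A)^2\PP(B)^2$. This limit tends to $0$ as $i\to\infty$. Now apply Cauchy-Schwarz, and let $n\to\infty$ and then $D\to\infty$.
\end{proof}

\begin{lemma}\label{lem:inv}
Let $\lambda_n\to\lambda$ be weakly convergent finite measures on $\R^d$, and let $r_n\to0$. Suppose that
\[
\lim_{D\to\infty}\limsup_{n\to\infty}\int_{D\le|\xi|\le Q/r_n}|\hat\lambda_n(\xi)|\,d\xi=0\quad\text{for every $Q>0$.}
\]
Then $\lambda$ has a bounded continuous density $g$, and $r_n^{-d}\lambda_n(z+r_nK)\to g(z)|K|$ uniformly in $z$.
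\end{lemma}

\begin{proof}
By Fatou's lemma, $\hat\lambda\in L^1$. Let $h\in L^1$ have the form $h(x)=\int e^{i\xi\cdot x}\phi(\xi)\,d\xi$ with $\phi\in C_c(\R^d)$. Then
\[
r_n^{-d}\int h\Big(\frac{x-z}{r_n}\Big)\,d\lambda_n(x)=\int\phi(r_n\xi)e^{-i\xi\cdot z}\hat\lambda_n(\xi)\,d\xi\to g(z)\int h
\]
uniformly in $z$. The function $1_K$ lies between two such functions whose integrals are arbitrarily close; this is the usual approximation behind~\cite[Theorem~10.7]{Breiman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (H2) and Lemma~\ref{lem:davie} below, $\Lip\Phi_{1,n}$ is tight. Single steps have size $O(1/a_n)$, so $X_n\circ f-X_n\to0$ in probability. Also $|R_n^*\circ f-R_n^*|\le1$. Hence Lemma~\ref{lem:mix} applies to bounded Lipschitz functions of $(X_n,R_n^*/a_n)$. It follows that restricting to $A\cap f^{-n}B$ multiplies each limit law by $\PP(A)\PP(B)$.

Suppose first that $A,B$ have finite depth. The sequence $r_n/Q$ is admissible for each $Q>0$. Therefore (b) follows from Theorem~\ref{thm:F}(a) and Lemma~\ref{lem:inv}. Letting $n\to\infty$ in the Fourier bound shows that $g_\Lambda$ is smooth. Cases (i), (ii), (iii) of~(c) follow in the same way from parts (b), (c), (a) of Theorem~\ref{thm:F} respectively. In case~(ii), we use that $1/r_n\ll a_n$ and
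\[
\int_{1\le|\xi|\le Ca_n}n^{1-\beta}|\xi|^{-\beta}\,d\xi\ll n^{1-\beta}(1+a_n^{d-\beta}),
\]
which tends to $0$ for $\beta$ close to $\alpha$ because $d<\alpha^2$.

A set with null boundary lies between two sets of finite depth with almost equal measures, and these can be taken thin if the set is thin. The limit densities are bounded, so (b) and~(c) hold as stated.

For~(a), note that $\PP(R_n^*>\Lambda a_n)\ll\Lambda^{-\beta}+o(1)$ by~\eqref{eq:tail}. Hence every subsequence has a further subsequence along which $(X_n,R_n^*/a_n)$ converges in distribution. The proof of~(b) applies along this subsequence, so $X$ has density $g=\sup_\Lambda g_\Lambda$. For $A,B$ of finite depth, $P_n^\Lambda\to\varkappa g_\Lambda$ pointwise and $\int P_n^\Lambda\to\varkappa\int g_\Lambda$. By Scheff\'e's lemma, the convergence is in $L^1$. Since $\int(P_n-P_n^\Lambda)\le|K|\,\PP(R_n^*>\Lambda a_n)$, we obtain~(a) on letting $\Lambda\to\infty$. General $A,B$ are handled by approximation in measure.
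\end{proof}

\section{Preliminaries on compositions of diffeomorphisms}\label{sec:prel}

\subsection{Estimates in $p$-variation}

For adjacent intervals $I<I'$ we have $Z^{(2)}_{I\cup I'}=Z_I^{(2)}+Z_{I'}^{(2)}+Z_I\otimes Z_{I'}$, and so $\langle z\rangle_{I\cup I'}\le\langle z\rangle_I+\langle z\rangle_{I'}$. Hence $\tn\cdot$ is subadditive under concatenation, and $\tn z\le\sum_t|z_t|$. By definition, $\tn\cdot^p$ is superadditive. Expanding the double sums for $z+z'$ on each interval of a partition gives
\begin{equation}\label{eq:pert}
\tn{z+z'}\le2\Big(\tn z+\sum_t|z'_t|\Big).
\end{equation}

Let $\tilde b=(b,b_0)$. For a sequence $z$ in $\R^{m+1}$, let $\Phi[z]$ be the composition of the maps $x\mapsto x+\tilde b(x)z_t$. The system~\eqref{eq:fs} has the \emph{driver} $z_t=(a_n^{-1}v\circ f^t,\,n^{-1})$. The next estimate is due to Davie~\cite{Davie08}; we recall the argument.

\begin{lemma}\label{lem:davie}
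There exists $c_0>0$ such that the following holds for all $k,D\ge1$. If $\tn z\le D$ and $\max|z_t|\le c_0$, then $\Phi[z]$ is a diffeomorphism and
\[
\|\Phi[z]^{\pm1}-\id\|_k\le C\tn z,\qquad \Big\|\Phi[z]-\id-\tilde b\sum_tz_t\Big\|_k\le C\tn z^2,
\]
where $C$ depends only on $k$, $D$, $\tilde b$.
\end{lemma}

\begin{proof}
First let $\tn z$ be small. For $I=[t,t')$, set $\varpi(I)=\tn{(z_i)_{i\in I}}^p$ and
\[
J_I=x_{t'}-x_t-\tilde b(x_t)Z_I-(D\tilde b\,\tilde b)(x_t)Z_I^{(2)}.
\]
Note that $J_I=0$ for single steps. By Taylor's theorem, if $I<I'$ are adjacent and $|J_I|\le\varpi(I)^{2/p}$, then $|J_{I\cup I'}-J_I-J_{I'}|\le C_1\varpi(I\cup I')^{3/p}$. Each $I$ splits into an interval, a single step and a second interval, where both intervals have $\varpi\le\frac12\varpi(I)$. Since $p<3$, we can define $C_2$ by $2^{1-3/p}C_2+2C_1=C_2$. Induction on $\#I$ gives $|J_I|\le C_2\varpi(I)^{3/p}$ provided that $C_2\tn z\le1$. This proves the estimates for $\Phi[z]$ in $C^0$.

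The jets $(x_t,Dx_t,\dots,D^kx_t)$ satisfy a recursion of the same form. Cut off its coefficients where $(Dx_t,\dots,D^kx_t)$ is further than $1$ from its initial value. The estimate just proved applies, and shows that the cut-off region is not reached when $\tn z$ is small. This gives the estimates in $C^k$, and those for the inverse follow.

In general, $z$ splits into a bounded number of pieces, each of which has small norm or is a single step. Single steps are diffeomorphisms with uniform $C^k$ bounds when $c_0$ is small.
\end{proof}

\subsection{Commutators and cancellation}

\begin{lemma}\label{lem:comm}
Let $P=\id+\sigma V$ and $Q=\id+\sigma'W$, where $\|V\|_k,\|W\|_k\le D$, $k\ge2$, and $\sigma,\sigma'>0$ are small. Then
\[
\big\|PQP^{-1}Q^{-1}-\id-\sigma\sigma'[V,W]\big\|_{k-2}\le C(k,D)\,\sigma\sigma'(\sigma+\sigma').
\]
\end{lemma}

\begin{proof}
By Taylor's theorem, $PQ-QP=\sigma(V\circ Q-V)-\sigma'(W\circ P-W)$ equals $\sigma\sigma'[V,W]$ up to the stated error. Now use $PQP^{-1}Q^{-1}-\id=(PQ-QP)\circ(QP)^{-1}$.
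\end{proof}

\begin{defn}\label{def:cancel}
Let $h$ be a random diffeomorphism of $\R^d$ taking countably many values, and let $h'$ be an independent copy. We call $h$ \emph{$c$-cancelling at $(z,\xi)$} if for every $\phi\in L^2(\R^d)$ there is a diffeomorphism $G$ such that
\begin{itemize}
\item[(i)] $c\,|\phi\circ G-\phi|_2^2\le\E|\phi\circ h-\phi\circ h'|_2^2$;
\item[(ii)] $\|G-\id\|_0\le(c|\xi|)^{-1}$ and $\Lip(G-\id)\le\frac12$;
\item[(iii)] $|e^{i\xi\cdot(Gx-x)}-1|\ge c$ whenever $|x-z|\le c$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:cancel}
Let $\gamma\in(0,1)$, $q\ge1$, $c\in(0,1)$, and let $k$ satisfy $\gamma k>d+q(d+2)$. The following holds when $\rho=|\xi|$ is sufficiently large. Let $h_1,\dots,h_J$, $J\le(\log\rho)^3$, be independent random diffeomorphisms with $\|h_i-\id\|_k\le\rho^{-2\gamma}$. If at least $(\log\rho)^2$ of them are $c$-cancelling at $(z,\xi)$, then
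\[
\big|\E\,e^{i\xi\cdot h_J\circ\dots\circ h_1(z)}\big|\le\rho^{-q}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function equal to $1$ for $|x-z|\le c/4$ and to $0$ for $|x-z|\ge c/2$. Define $\phi_J(x)=\chi(x)e^{i\xi\cdot x}$ and $\phi_{i-1}=\E\,\phi_i\circ h_i$. Write $\phi_i(x)=e^{i\xi\cdot x}u_i(x)$. The maps $H_i=h_J\circ\dots\circ h_{i+1}$ satisfy $\|H_i-\id\|_k\le\rho^{-\gamma}$, and
\[
u_i(x)=\E\big(\chi(H_ix)\,e^{i\xi\cdot(H_ix-x)}\big).
\]
Hence $u_i$ is supported in $\{|x-z|\le c\}$, and $\|D^lu_i\|_0\ll\rho^{(1-\gamma)l}$ for $l\le k$. We have to estimate $|u_0(z)|$.

The variance identity and a change of variables give
\begin{equation}\label{eq:var}
|\phi_{i-1}|_2^2\le(1+C\rho^{-2\gamma})|\phi_i|_2^2-\tfrac12\E|\phi_i\circ h_i-\phi_i\circ h_i'|_2^2.
\end{equation}
Suppose that $h_i$ is cancelling and that $|u_i|_2\ge\rho^{-\gamma k/2}$. By interpolation,
\[
|Du_i|_2\ll|u_i|_2^{1-1/k}|D^ku_i|_2^{1/k}\ll\rho^{1-\gamma/2}|u_i|_2.
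\]
Let $G$ correspond to $\phi_i$. By~(ii), $|u_i\circ G-u_i|_2\ll\rho^{-1}|Du_i|_2\ll\rho^{-\gamma/2}|u_i|_2$. By~(iii),
\[
|\phi_i\circ G-\phi_i|_2\ge c|u_i|_2-|u_i\circ G-u_i|_2\ge\tfrac c2|u_i|_2.
\]
Then (i) and~\eqref{eq:var} imply that $|u_{i-1}|_2^2\le(1-c^3/16)|u_i|_2^2$.

The factors $1+C\rho^{-2\gamma}$ have product at most $2$. Either $|u_i|_2<\rho^{-\gamma k/2}$ for some $i$, or the above contraction occurs $(\log\rho)^2$ times. In both cases, $|u_0|_2\le2\rho^{-\gamma k/2}$. Finally, $\Lip u_0\le\rho$, so $|u_0(z)|^{d+2}\ll\rho^d|u_0|_2^2\ll\rho^{d-\gamma k}$.
\end{proof}

\section{Fourier decay for Young towers}\label{sec:F}

In this section, we prove Theorem~\ref{thm:F}. Subsection~\ref{sec:words} constructs the words used for resampling, and Subsection~\ref{sec:class} defines the resampling. Subsection~\ref{sec:reg} proves cancellation for regular orbits, and Subsection~\ref{sec:irreg} estimates the measure of the remaining orbits.

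We may take $q\ge2$, and we take $\Lambda=1$ for parts (b) and~(c). Set
\[
\rho=|\xi|,\qquad\eps=1/a_n,\qquad L=\lceil(\log\rho)^2\rceil,\qquad N=\lceil n\rho^{-\beta/s}\rceil.
\]
It suffices to consider large $\rho$. In this section, $o(\cdot)$ refers to $\rho\to\infty$, uniformly in $n$ subject to $\rho\le1/r_n$. By admissibility, $\rho\ll a_n^s$. In particular, $n\to\infty$ and $\eps\ll\rho^{-1/s}$. Fix $k\ge2s+2$ as in Lemma~\ref{lem:cancel} with $\gamma=1/(4s)$.

\subsection{Buffers and cores}\label{sec:words}

The \emph{duration} of a word $w$ is $R(w)=\sum_iR(w_i)$. Let $\Omega_\ell$ be the set of words of duration $\ell$. Their cylinders partition $Y\cap f^{-\ell}Y$, so $\mu(\Omega_\ell)\to1/\bR$ by mixing. Define
\[
\partial(w)=\sum_{i<|w|}R(w_i)\big(\theta^i+\theta^{|w|-1-i}\big).
\]
By~\eqref{eq:holder},
\begin{equation}\label{eq:bdry}
\sum_{t<R(w)}|v(f^ty)-v(f^ty')|\ll\partial(w)\quad\text{for $y,y'\in[w]$.}
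\end{equation}
The functions $\sum_{i\ge0}\theta^iR(y_{\pm i})$ are integrable on $Y$ and $f^\ell$ preserves measure. By Markov's inequality, $\mu(w\in\Omega_\ell:\partial(w)>D)\ll1/D$ uniformly in $\ell$.

Let $\cU$ be the set of words $u$ of duration $\lceil2\bR L\rceil$ with $|u|\ge L$ and $\partial(u)\le C_0$. We call these words \emph{buffers}. By the preceding estimate and the ergodic theorem, we can fix $C_0$ so that $\mu(\cU)\ge1/(2\bR)$ for large $\rho$.

The words to be resampled are called \emph{cores}. They are supplied by the next two lemmas.

\begin{lemma}\label{lem:core}
For each $\delta>0$, there exist $C_\delta,\ell_\delta$ with the following property. For $\ell\ge\ell_\delta$ and $e\in\{0,e_1,\dots,e_{m'}\}$, there is a set $\cW(\ell,e)\subset\Omega_\ell$ with $\mu(\cW(\ell,e))\ge1/C_\delta$ such that, for all $w\in\cW(\ell,e)$ and $y\in[w]$,
\[
\max_iR(w_i)\le C_\delta a_\ell,\qquad\tn v_\ell(y)\le C_\delta a_\ell,\qquad|v_\ell(y)-a_\ell e|\le\delta a_\ell.
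\]
\end{lemma}

\begin{proof}
By (H1) and Lemma~\ref{lem:mix}, the measure of $Y\cap f^{-\ell}Y\cap\{|v_\ell-a_\ell e|<\frac12\delta a_\ell\}$ is bounded below for large $\ell$. Remove the points with $\tn v_\ell>Da_\ell$, those with $\max_{0\le i<\ell}R(y_i)>Da_\ell$, and those whose word in $\Omega_\ell$ has $\partial(w)>D$. By (H2) and~\eqref{eq:tail}, half of the measure remains if $D$ is large. Let $\cW(\ell,e)$ consist of the words of the remaining points. The estimates extend to the whole of $[w]$ by~\eqref{eq:bdry} and~\eqref{eq:pert}.
\end{proof}

\begin{lemma}\label{lem:per}
Let $v$ be aperiodic and let $Q\subset\R^m\setminus\{0\}$ be compact. There exist $c>0$ and a finite set $\cW_*$ of words of equal duration, both independent of $\rho$, such that each $\eta\in Q$ has a pair $w,w'\in\cW_*$ with the following property. Let $u,u'\in\cU$ and $y\in[uwu']$, and obtain $y'$ from $y$ by replacing $w$ by $w'$. Then, with $\ell=R(uwu')$,
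\[
|e^{i\eta\cdot(v_\ell(y)-v_\ell(y'))}-1|\ge c.
\]
\end{lemma}

\begin{proof}
For a word $\pi$, let $\Sigma(\pi)$ be the value of $v_{R(\pi)}$ at the periodic sequence generated by $\pi$. By compactness, there exist $c>0$ and finitely many pairs $(\pi_1,\pi_2)$ with $R(\pi_1)=R(\pi_2)$ such that each $\eta\in Q$ satisfies $|e^{i\eta\cdot(\Sigma(\pi_1)-\Sigma(\pi_2))}-1|\ge2c$ for one of the pairs. For each pair, let
\[
w=\pi_1^{2D+1}\pi_2^{2D}o,\qquad w'=\pi_1^{2D}\pi_2^{2D+1}o.
\]
The word $o$ depends on the pair and makes all the durations equal. We take its symbols from a fixed finite set on which $\gcd R=1$.

Delete the middle copy of $\pi_1$ from $w$. The sum of $v$ over that copy is $\Sigma(\pi_1)+O(\theta^D)$. A symbol at distance $i$ from the deleted copy has the same neighbours as before up to distance $i+D-1$. By~\eqref{eq:holder} and the bound $\partial(u),\partial(u')\le C_0$, the sum over the rest of $uwu'$ changes by $O(\theta^D)$. Deleting the middle copy of $\pi_2$ from $w'$ produces the same sequence. Hence $v_\ell(y)-v_\ell(y')=\Sigma(\pi_1)-\Sigma(\pi_2)+O(\theta^D)$, and it suffices to take $D$ large.
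\end{proof}

\subsection{Resampling the itinerary}\label{sec:class}

The construction involves constants $\Gamma\ge1$ and $\delta,\kappa\in(0,1)$. The value of $\Gamma$ is specified in Subsection~\ref{sec:irreg} and does not depend on $\delta,\kappa$. We choose $\delta,\kappa$ small in terms of $\Gamma$ in Subsection~\ref{sec:reg}. The lower bound on $\rho$ is chosen last.

For each bracket length $l\in[j,s]$, we define a set of cores $\cW_l$ and a scale $\sigma_l$.

\smallskip\noindent\emph{Ordinary case: $(\eps a_{\ell_\delta})^l\rho\le\kappa$.}
Let $\ell_l$ be the largest integer such that $(\eps a_{\ell_l})^l\rho\le\kappa$. Set $\sigma_l=\eps a_{\ell_l}$ and $\cW_l=\bigcup_e\cW(\ell_l,e)$. We take $\ell_\delta$ large enough that
\begin{equation}\label{eq:scale}
\kappa/2\le\sigma_l^l\rho\le\kappa,\qquad a_{\ell_l}\ge1/\delta.
\end{equation}

\noindent\emph{Microscopic case: $(\eps a_{\ell_\delta})^l\rho>\kappa$.}
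For large $\rho$, admissibility implies that $l=1$, that $v$ is aperiodic, and that $1\ll\eps\rho\ll1$. Set $\sigma_1=\eps$ and $\cW_1=\cW_*$. Here Lemma~\ref{lem:per} is applied with $Q=\{c_1\le|\eta|\le1/c_1\}$, where $c_1$ is small in terms of $\Gamma,\delta,\kappa$.
\smallskip

In both cases, $\eps\le\sigma_l\ll\rho^{-1/s}$. A \emph{block of type $l$} is a word $uwu'$ with $u,u'\in\cU$ and $w\in\cW_l$. A \emph{chain} is a concatenation of blocks of types $j,j+1,\dots,s$. All chains have the same duration $\bl$, and the durations of the parts determine the decomposition uniquely. By~\eqref{eq:gibbs}, the set of chains has measure $\gg1$. Each symbol in a chain has $R=o(a_n)$.

Let $\beta<\beta'<\alpha$. By~\eqref{eq:potter}, both $1$ and $\ell_l$ are $O(n\rho^{-\beta'/s})$. Hence for large $\rho$,
\begin{equation}\label{eq:N}
N\ge3L^2\bl.
\end{equation}

The \emph{slots} are the time intervals $[n-i\bl,n-(i-1)\bl)$, $i\ge1$. A slot is \emph{successful} for $\omega\in\Delta$ if the orbit of $\omega$ lies in the base at both endpoints and reads a chain in between.

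Let the \emph{itinerary} of $\omega$ record its level at time $0$, the symbols read during $[0,n]$, and a further $n^2$ symbols on each side. Suppose that $\omega$ has at least $L$ successful slots in $[0,n)$. The latest $L$ of them contain $J=(s-j+1)L$ cores. Define the \emph{class} of $\omega$ to be the set of points whose itinerary is obtained by replacing these $J$ cores with arbitrary cores of the same types. Such replacements do not change which slots are successful, so distinct classes are disjoint. The indicator functions of $A\cap f^{-n}B$ and $\{R_n^*\le\Lambda a_n\}$ are constant on classes, because buffers have length at least $L$ and core symbols have $R=o(a_n)$.

Let $n_i=n-(\varrho_0+\dots+\varrho_i)$ be the starting time of $I_i$, and let $\Theta_t=\Phi_{t,n}$.

\begin{defn}
A point $\omega\in\Delta$ is \emph{regular} if
\begin{itemize}
\item[(R1)] there are at least $L$ successful slots in $[n_N,n)$;
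\item[(R2)] the derivatives of $\Theta_t^{\pm1}$ of orders $1,\dots,k+1$ are bounded by $\Gamma$ for $n_{2N}\le t\le n$;
\item[(R3)] $\Lip\Theta_t\le\Gamma\theta^{-i/4}$ for $i>2N$ and $n_i\le t\le n$;
\item[(R4)] $R_n^*\le\rho^qa_n$.
\end{itemize}
\end{defn}

\subsection{Cancellation in the class of a regular point}\label{sec:reg}

\begin{prop}\label{prop:class}
If a class $\cC$ contains a regular point, then $|\E(e^{i\xi\cdot X_n}\,|\,\cC)|\le3\rho^{-q}$.
\end{prop}

\begin{proof}
Fix a regular point $\omega\in\cC$. Throughout the proof, $\Theta_t$ and $I_i$ refer to $\omega$, and $z=X_n(\omega)$.

\smallskip\noindent\emph{Step 1: The cores are almost independent.}
Itineraries in $\cC$ have the form $u_0w_1u_1\cdots w_Ju_J$, where the $w_i$ are the variable cores and the $u_i$ are fixed words of length at least $L$. By repeated use of~\eqref{eq:gibbs}, the probability of this itinerary is proportional to
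\[
e^{O(J\theta^L)}\prod_{i=1}^J\mu(u_{i-1}w_iu_i).
\]
With an error at most $\rho^{-q}$, we may therefore take $w_1,\dots,w_J$ to be independent, where $w_i$ takes each allowed value $w$ with probability $\gg\mu(w)$.

\smallskip\noindent\emph{Step 2: $X_n$ is almost a composition of independent maps.}
Let $[t_i',t_i'')$ be the time interval of the $i$th block, and let $\sigma$ be the scale of its type. Let $\omega^{i,w}$ be $\omega$ with only the $i$th core replaced by $w$. For this point, denote the map $\Phi_{t_i',t_i''}$ by $g_i(w)$, and the sum of $v$ over the block by $\Sigma_i(w)$.

The driver of the block has norm $O(\sigma+\eps L)$, by Lemma~\ref{lem:core} and~\eqref{eq:potter}. Also $(\sigma+\eps L)^2=o(\sigma)$. By~\eqref{eq:bdry}, the buffers contribute $O(1)$ to $\Sigma_i(w)-\Sigma_i(w')$, so this difference is $O(\sigma/\eps)$. Apply Lemma~\ref{lem:davie}. The drift terms cancel because the durations agree, and we obtain
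\begin{equation}\label{eq:g}
g_i(w)g_i(w')^{-1}=\id+\eps\,b\,(\Sigma_i(w)-\Sigma_i(w'))+o(\sigma)\quad\text{in $C^k$.}
\end{equation}
Define $h_i(w)=\Theta_{t_i''}\,g_i(w)\,\Theta_{t_i'}^{-1}$. Then $h_i(w)=\id$ when $w$ is the original core, and
\begin{equation}\label{eq:h}
h_i(w)h_i(w')^{-1}=\Theta_{t_i''}\,g_i(w)g_i(w')^{-1}\,\Theta_{t_i''}^{-1}.
\end{equation}
By (R1) and (R2), $\|h_i(w)-\id\|_k\ll\sigma$, and this is at most $\rho^{-2\gamma}$.

Let $\omega'\in\cC$ have cores $w_1,\dots,w_J$. Write $h_i=h_i(w_i)$ and $H=h_J\circ\dots\circ h_1$. We claim that
\begin{equation}\label{eq:approx}
|X_n(\omega')-H(z)|\le\rho^{-q-1}.
\end{equation}
Define $\hat v_t=v(f^t\omega^{i,w_i})$ if $t$ lies in the $i$th block, and $\hat v_t=v(f^t\omega)$ if $t$ lies in none of the $J$ blocks. If~\eqref{eq:fs} is forced by $\hat v_t$, then its final position is exactly $H(z)$. Let $\hat\Theta_t$ be its solution map from time $t$ to time $n$. Outside the blocks, $\hat\Theta_t$ is $\Theta_t$ followed by some of the $h_i$. Inside the $i$th block, it is a map close to the identity, followed by $\Theta_{t_i''}$ and some of the $h_i$. So $\Lip\hat\Theta_t$ obeys the bounds in (R2) and (R3) up to a constant factor. By telescoping,
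\[
|X_n(\omega')-H(z)|\ll\eps\sum_{t<n}\Lip(\hat\Theta_{t+1})\,|v(f^t\omega')-\hat v_t|.
\]

Let $D(t)$ be the distance, in symbols of $\omega'$, from the symbol at time $t$ to the nearest end of the itinerary or variable core outside its own block. Then $D(t)\ge L$, and $|v(f^t\omega')-\hat v_t|\ll\theta^{D(t)}$ by~\eqref{eq:holder}. Each value of $D$ is taken by at most $2J+2$ symbols. By (R4), each symbol occupies at most $\rho^qa_n$ times in $[0,n)$. Finally, $D(t)\ge i-N$ for $t\in I_i$, $i>2N$. Hence
\[
|X_n(\omega')-H(z)|\ll\rho^q\Big(J\theta^L+\sum_{i>2N}\theta^{i-N-i/4}\Big).
\]
Since $N\ge L\ge(\log\rho)^2$, this proves~\eqref{eq:approx}.

\smallskip\noindent\emph{Step 3: Each of the $L$ slots contains a cancelling map.}
Fix one of the slots, with right endpoint $t$. Let $\Theta=\Theta_t$, $x=\Theta^{-1}z$ and $\tilde\xi=D\Theta(x)^T\xi$, so that $\rho/\Gamma\le|\tilde\xi|\le\Gamma\rho$. Write $\Theta_*V=(D\Theta\,V)\circ\Theta^{-1}$. By (H5), there is a bracket $V$ of some length $l\in[j,s]$ such that
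\begin{equation}\label{eq:dir}
|\xi\cdot\Theta_*V(z)|=|\tilde\xi\cdot V(x)|\ge c\rho/\Gamma.
\end{equation}
Let $i$ be the index of the block of type $l$ in this slot, and let $\sigma=\sigma_l$. We have $\Theta_{t_i''}=\Theta\,\Phi_{t_i'',t}$, where $\Phi_{t_i'',t}=\id+o(1)$ in $C^{k+1}$. So~\eqref{eq:g} and~\eqref{eq:h} give
\begin{equation}\label{eq:ratio}
h_i(w)h_i(w')^{-1}=\id+\eps\,\Theta_*\big(b\,(\Sigma_i(w)-\Sigma_i(w'))\big)+o(\sigma)\quad\text{in $C^{2s}$.}
\end{equation}

Let $\phi\in L^2$. Set $\mathcal D^2=\E|\phi\circ h_i-\phi\circ h_i'|_2^2$ and $\operatorname{dev}(P)=|\phi\circ P-\phi|_2$. For diffeomorphisms $C^1$-close to the identity,
\begin{equation}\label{eq:dev}
\operatorname{dev}(PP')\le2\operatorname{dev}(P)+\operatorname{dev}(P'),\qquad\operatorname{dev}(P^{-1})\le2\operatorname{dev}(P).
\end{equation}

Consider the ordinary case. By Step~1, each set $\cW(\ell_l,e)$ has probability $\gg1$. Hence for each $a=1,\dots,m'$ there exist $w\in\cW(\ell_l,e_a)$ and $w'\in\cW(\ell_l,0)$ such that $P_a=h_i(w)h_i(w')^{-1}$ satisfies $\operatorname{dev}(P_a)\ll\mathcal D$. By Lemma~\ref{lem:core}, \eqref{eq:scale} and~\eqref{eq:ratio},
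\[
\|P_a-\id-\sigma\Theta_*(be_a)\|_{2s}\le C_\Gamma\delta\sigma
\]
for large $\rho$. Here and below, $c_\Gamma,C_\Gamma$ are independent of $\delta$ and $\kappa$. Let $G$ be the iterated commutator of the $P_a$ that corresponds to the bracket $V$. By~\eqref{eq:dev}, $\operatorname{dev}(G)\ll\mathcal D$. Since $\Theta_*$ preserves brackets, repeated use of Lemma~\ref{lem:comm} gives
\[
\|G-\id-\sigma^l\Theta_*V\|_1\le C_\Gamma\delta\sigma^l.
\]
Choose $\delta$ small in terms of $\Gamma$. Then by~\eqref{eq:scale} and~\eqref{eq:dir},
\[
c_\Gamma\kappa\le|\xi\cdot(Gx'-x')|\le C_\Gamma\kappa\quad\text{for $|x'-z|\le c_\Gamma$.}
\]
Choose $\kappa\le1/C_\Gamma$. All three conditions of Definition~\ref{def:cancel} now hold.

In the microscopic case, $V=be_a$ for some $a$. By~\eqref{eq:dir} and $1\ll\eps\rho\ll1$, the vector $\eta=\eps\,b(x)^T\tilde\xi$ lies in $Q$. Take $w,w'$ from Lemma~\ref{lem:per} and let $G=h_i(w)h_i(w')^{-1}$. Since $\cW_*$ is a fixed finite set, $\operatorname{dev}(G)\ll\mathcal D$. By~\eqref{eq:ratio}, $\|G-\id\|_1\ll1/\rho$ and
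\[
\xi\cdot(Gz-z)=\eta\cdot(\Sigma_i(w)-\Sigma_i(w'))+o(1).
\]
The function $\xi\cdot(G-\id)$ has bounded Lipschitz constant, so the three conditions hold again.

\smallskip
We have shown that at least $L$ of the maps $h_i$ are $c$-cancelling at $(z,\xi)$, with $c$ independent of $n$, $\xi$ and $\cC$. The result follows from Step~1, \eqref{eq:approx} and Lemma~\ref{lem:cancel}.
\end{proof}

\subsection{The measure of the irregular points}\label{sec:irreg}

Write $f^n\omega=(y,\tau)$. Let $\lambda=(n/N)^{1/8}$, so that $\lambda\gg\rho^{1/(8s)}$, and let $N_0=\lceil8sq\rceil$. Call a symbol \emph{large} if $R>\lambda a_N$. Choose $C_*$ so that each step of~\eqref{eq:fs} has Lipschitz constant at most $1+C_*\eps$, and define $c_*$ by $e^{2C_*c_*}=\theta^{-1/4}$. In the next lemma, slots and drivers are also considered at negative times.

\begin{lemma}\label{lem:E}
Outside a set $\cE$ with $\PP(\cE)\ll\rho^{-q}$, the following hold.
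\begin{itemize}
\item[(a)] The symbols $y_{-N},\dots,y_{-1}$ contain at least $L$ successful slots.
\item[(b)] At most $N_0$ of $y_{-2N},\dots,y_{-1}$ are large. The others have total duration at most $n/2$, and on each run of them the driver has norm at most $3$.
\item[(c)] Among $y_{-n},\dots,y_{-1}$, at most $L$ have $R>c_*a_n$, and none has $R>\rho^qa_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition on $(\tau,y_0)$ and use~\eqref{eq:gibbs} throughout.

(a) Reveal $y_{-1},y_{-2},\dots$ in groups of $3\bl$. Suppose that the symbols revealed so far reach back to time $t$. Let $t'$ be the largest slot endpoint with $t'\le t-\bl$. The slot ending at $t'$ is successful if the next symbols, read backwards, form a word in $\Omega_{t-t'}$ followed by a chain. This has conditional probability at least $c>0$, and it is decided by the next group. By~\eqref{eq:N}, there are $L^2$ such trials, involving distinct slots. The probability of fewer than $L$ successes is $O(e^{-c'L^2})$.

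(b) By~\eqref{eq:tail}, the probability of more than $N_0$ large symbols is at most $(C/\lambda)^{N_0}\ll\rho^{-q}$.

Call a word $w$ \emph{long} if $R(w)>C_1N$, or if $\tn v_{R(w)}>C_1a_N$ everywhere on $[w]$. Read $y_{-2N},\dots,y_{-1}$ from left to right, and cut whenever the word since the last cut becomes long. By Markov's inequality and (H2), we can fix $C_1$ so that, given the symbols up to a cut, a further cut occurs with probability at most $\frac12$. So with probability $1-O(2^{-\lambda})$ there are at most $\lambda$ pieces.

Each piece consists of a word $w$ that is not long, followed by at most one symbol. Hence the symbols that are not large have total duration at most $\lambda(C_1N+\lambda a_N)\ll\lambda^2N=o(n)$. Some point of $[w]$ satisfies $\tn v_{R(w)}\le C_1a_N$. Compare the values of $v$ along its orbit with the actual values. By~\eqref{eq:holder}, the differences, summed over the symbols that are not large, total $O(\lambda a_N)$. By~\eqref{eq:pert} and subadditivity, the values of $v$ on any run without large symbols have norm $O(\lambda^2a_N)$. This is $o(a_n)$ by~\eqref{eq:potter}. A further application of~\eqref{eq:pert} accounts for the drift.

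(c) By~\eqref{eq:tail}, the two statements fail with probabilities at most $C^L/L!$ and $C\rho^{-q}$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:F}]
Let $S$ be $S_n\cap\{R_n^*\le\Lambda a_n\}$ in part~(a), and $S_n$ in parts (b) and~(c). The function $1_S$ is constant on classes, and Proposition~\ref{prop:class} applies to the class of every regular point. Hence
\begin{equation}\label{eq:final}
|\E(1_Se^{i\xi\cdot X_n})|\le3\rho^{-q}+\PP(\omega\in S:\text{$\omega$ is not regular}).
\end{equation}

We claim that $\omega\notin\cE$ is regular provided that
\begin{equation}\label{eq:star}
\varrho_i\le\Lambda a_n\max\{1,i/(2N)\}\quad\text{for all $i\ge0$.}
\end{equation}
By Lemma~\ref{lem:E}(b), $n-n_{2N}\le n/2+(N_0+1)\Lambda a_n<n$. So the slots in Lemma~\ref{lem:E}(a) lie in $[0,n)$, which gives (R1). The driver on $[n_{2N},n)$ has norm at most $C(N_0+1)(1+\Lambda)$. By Lemma~\ref{lem:davie}, (R2) holds with a constant $\Gamma$ that is independent of $\delta,\kappa$. By Lemma~\ref{lem:E}(c) and~\eqref{eq:N},
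\[
\eps\sum_{2N<i'\le i}\varrho_{i'}\le c_*i+L\Lambda i/(2N)\le2c_*i\quad\text{for $i>2N$.}
\]
This gives (R3), by the choice of $c_*$. Finally, (R4) follows from Lemma~\ref{lem:E}(c) and the bound on $\varrho_0$. This proves the claim.

Condition~\eqref{eq:star} holds when $R_n^*\le\Lambda a_n$, so part~(a) follows from~\eqref{eq:final}.

If $B$ is thin, then $\PP(f^{-n}B\cap\{\varrho_i>t\})\ll\mu(R>t)$ for all $i\ge0$. (Thinness is needed only for $i=0$.) By~\eqref{eq:tail}, the subset of $f^{-n}B$ on which~\eqref{eq:star} fails has measure
\[
\ll n^{-1}\sum_{i\ge0}\max\{1,i/(2N)\}^{-\beta}\ll N/n\ll\rho^{-\beta/s}.
\]
This proves part~(b).

For part~(c), assume (T). We show that $\omega\notin\cE$ is regular provided that
\begin{equation}\label{eq:star2}
\varrho_0\le\rho^qa_n\qquad\text{and}\qquad\varrho_i<n/(2N_0+2)\quad\text{for $0\le i\le2N$.}
\end{equation}
Conditions (R1) and (R4) follow as before. For $t\ge n_{2N}$, the map $\Theta_t$ is a composition of at most $2N_0+2$ maps. Each of these is controlled either by Lemma~\ref{lem:davie} or by (T), so (R2) holds. For $i>2N$ and $t\ge n_i$, Lemma~\ref{lem:E}(c) and (T) give $\Lip\Theta_t\le\Gamma e^{C_*c_*i}C^L$. Since $L=o(N)$, this implies (R3).

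By~\eqref{eq:tail}, the subset of $f^{-n}B$ on which~\eqref{eq:star2} fails has measure $O(\rho^{-q}+Nn^{-\beta})$. Part~(c) now follows from~\eqref{eq:final}.
\end{proof}

\section{Applications to intermittent and hyperbolic systems}\label{sec:app}

\subsection{Intermittent maps}

Let $T$ be the map~\eqref{eq:PM}. The first return map to $[\frac13,\frac23]$ is a full-branch Gibbs-Markov map, and the return time $R$ takes the value $1$. The excursions towards each neutral fixed point have tails asymptotic to $c_Tt^{-\alpha}$ for some $c_T>0$. H\"older observables lift to observables on $\Delta$ satisfying~\eqref{eq:holder}. For these facts, see~\cite[Section~8.1]{MPT}. Intervals lift to sets with null boundary, and these sets are thin if the interval is bounded away from $0$ and $1$.

We use the following results of~\cite[Theorems~1.1, 1.3 and~2.6, and Section~6.2]{CFKM20}. Let $W^0,W^1$ be independent centred stable processes with positive jumps, where jumps larger than $u$ occur at rate $c_T\bR^{-1}u^{-\alpha}$. Let $v$ be H\"older with mean zero and $v(0),v(1)\ne0$. Then:
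\begin{itemize}
\item the process $t\mapsto a_n^{-1}v_{[nt]}$ converges in the strong $M_1$ topology to $v(0)W^0+v(1)W^1$;
\item its $p'$-variation is tight for every $p'>\alpha$;
\item jointly with this convergence, $X_n\to_dX(1)$, where $X$ solves~\eqref{eq:Marcus}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:PM}]
Since $\alpha>1$, each $W^i(1)$ has support $\R$. So (H1) holds with $E=\operatorname{span}\{v(0),v(1)\}$. For $p'<2$, Young's inequality bounds $|Z_I^{(2)}|$ by a constant times the square of the $p'$-variation on $I$. This gives (H2) with $p=2$. Hypotheses (H3) and (H4) were recalled above, and (H5) is assumed.

It remains to identify the joint limit in Theorem~\ref{thm:main}(b). Choose a mean zero H\"older function $u$ that equals $1$ outside $[\frac13,\frac23]$, and apply the quoted results to $(v,u)$. Then $U_n(t)=a_n^{-1}u_{[nt]}$ converges, jointly with $X_n$, to $U=W^0+W^1$. Let $U^*$ be the largest jump of $U$ on $[0,1]$, and consider a subsequential limit $(X(1),U,R^*)$ of $(X_n,U_n,R_n^*/a_n)$.

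The process $U_n$ increases by $R_n^*/a_n+o(1)$ over a time interval of length $R_n^*/n$, which tends to $0$ in probability. By $M_1$ convergence, $R^*\le U^*$. On the other hand, there are $n/\bR+o(n)$ excursions in $[0,n)$, and the incomplete ones have tight lengths. The sequence $R(y_i)$ is $\psi$-mixing, so its maximum has the same limit law as in the independent case~\cite[Chapter~3]{LLR}. Thus
\[
\PP(R^*\le\Lambda)=\exp(-2c_T\bR^{-1}\Lambda^{-\alpha})=\PP(U^*\le\Lambda).
\]
Hence $R^*=U^*$ almost surely, and $(X_n,R_n^*/a_n)\to_d(X(1),U^*)$.

Parts (a) and (b) now follow from Theorem~\ref{thm:main}(a,b), with $g=\sup_\Lambda g_\Lambda$. The pointwise lower bound holds because $P_n\ge P_n^\Lambda$. Part~(c) with $d=1$ is Theorem~\ref{thm:main}(c)(i).

For the last assertion, we verify (T). During an excursion towards $i$, the observable $v$ is close to $v(i)$ at all but a bounded number of steps. At each of these steps, $e_i\cdot x_t$ increases by at least $c\eps$. So only $O(1/\eps)$ steps start in the supports of $b_0$ and $Db$, and each such step is $\id+O(\eps)$ in $C^k$. The other steps are locally translations. By the chain rule, (T) holds, and Theorem~\ref{thm:main}(c)(ii) applies.
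\end{proof}

\subsection{The bracket condition and unbounded densities}

Here we justify Example~\ref{ex:generic}. If $v(0),v(1)$ are linearly independent, then any pair $V_0,V_1$ arises from some $b$. Fix $j\ge1$ and consider the $2d$ vectors
\begin{equation}\label{eq:ad}
(\operatorname{ad}V_1)^lV_0(x),\qquad j-1\le l\le j+2d-2.
\end{equation}
If $V_1(x)\neq0$, then in coordinates that straighten $V_1$ these vectors are, up to sign, distinct derivatives of $V_0$. So they fail to span $\R^d$ on a set of jets of codimension $d+1$. The same holds with $V_0$ and $V_1$ exchanged, and the condition $V_0(x)=V_1(x)=0$ has codimension $2d>d$. By Thom's transversality theorem, an open and dense set of periodic pairs is of type $(j,j+2d-1)$. Intersecting over $j$ gives a residual set.

For the pair~\eqref{eq:fields}, suppose that $\xi$ annihilates the vectors~\eqref{eq:ad}. Then $2d$ consecutive derivatives of $t\mapsto\sum_i\xi_i\sin(x^i+it)$ vanish at $t=0$. This function has the $2d$ distinct nonzero frequencies $\pm1,\dots,\pm d$, so $\xi=0$. Uniformity in $x$ follows from periodicity.

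Unbounded transition densities were found in~\cite{KRS} for It\^o equations with singular stable noise and $\alpha<1$. In our setting, they are caused by a late jump towards a sink.

\begin{prop}
Let $b_0=0$, let $V_0,V_1$ be given by~\eqref{eq:fields}, and let $d\ge2$. Then $g\notin L^\infty$. Consequently, $\sup_zP_n(z)\to\infty$ whenever $\varkappa>0$.
\end{prop}

\begin{proof}
The basins of the hyperbolic sinks $2\pi\Z^d$ of $V_0$ have full Lebesgue measure, and $X(1)$ has a density. So there exist a sink $z$ and an open set $O$, relatively compact in its basin, such that $\PP(X(1-t)\in O)\gg1$ for small $t$.

Let $r>0$ be small, and set $t=r^\alpha$ and $u=C\log(1/r)$. For $C$ large, the flow of $V_0$ for any time at least $u$ maps a fixed neighbourhood of $\overline O$ to within $r$ of $z$. Remove from $W^0$ the jumps larger than $u$ in $[1-t,1]$. With probability $\gg tu^{-\alpha}$, exactly one jump is removed. Fix $p'\in(\alpha,2)$. By self-similarity, the remaining noise has $p'$-variation $O(r)$ on $[1-t,1]$ with probability at least $\frac12$. These two events and $\{X(1-t)\in O\}$ are independent.

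When all three events occur, Young's estimate shows that $X$ moves by $O(r)$ before the removed jump and by $O(r)$ after it. Hence
\[
\PP(|X(1)-z|\le Cr)\gg r^\alpha(\log1/r)^{-\alpha}.
\]
Since $\alpha<2\le d$, the density is unbounded. The last statement follows from Theorem~\ref{thm:PM}(a).
\end{proof}

\subsection{Nonuniformly hyperbolic maps}

Let $(T,M,\mu_M)$ be a mixing map modelled by a two-sided Young tower~\cite{Young98,Young99}. Coding the base by past and future itineraries exhibits $T$ as a factor of a tower as in Section~\ref{sec:abs}, and H\"older observables satisfy~\eqref{eq:holder}.

\begin{rmk}
The tower may have period $D=\gcd R>1$. Theorem~\ref{thm:main} still holds when $A,B$ are lifted from $M$. Indeed, the proof of Lemma~\ref{lem:mix} for such sets uses only that $T$ is mixing. In Section~\ref{sec:F}, work on each cyclic component separately, take all durations to be multiples of $D$, and shift the slots by less than $D$ so that their endpoints are possible return times. In Lemma~\ref{lem:core}, apply Lemma~\ref{lem:mix} to $f^D$ on the component containing the base. The limit in (H1) is the same on every component, since $v_n\circ f-v_n$ is bounded.
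\end{rmk}

\paragraph{Billiards with a flat cusp}
Let $T$ be the collision map of a dispersing billiard with a flat cusp as in~\cite{JZ18}, with associated exponent $\alpha\in(1,2)$. Let $v$ be a mean zero H\"older observable as in~\cite{CKM24}, and let $a_n=n^{1/\alpha}$. It is shown in~\cite{CKM24} that $a_n^{-1}v_n$ converges to a centred $\alpha$-stable law, that the corresponding process is tight in $p'$-variation for some $p'<2$, and that $X_n$ converges in distribution. The support of a centred stable law with $\alpha>1$ is a linear subspace, so (H1), (H2) and (H4) hold. By~\cite[Proposition~8.8]{BMT21}, $\mu(R>t)\sim ct^{-\alpha}$, which gives (H3). Hence, under (H5), the limit has a density and the MLLT holds in $L^1$ at all admissible scales, for all measurable $A,B\subset M$.

\paragraph{The diffusive regime}
Suppose that $\mu(R>t)$ decays faster than any power of $t$, as for Sinai billiards~\cite{Young98}. Let $a_n=n^{1/2}$. Hypothesis (H1) is the central limit theorem and (H3) is immediate. By~\cite{CFKMZ22,KM16}, (H2) holds for $p\in(2,3)$ and (H4) holds with $X$ the value at time $1$ of a diffusion. Moreover, $\PP(R_n^*>a_n)$ decays faster than any power of $n$. Under (H5), Theorem~\ref{thm:main}(c)(iii) therefore gives the uniform MLLT without truncation, in every dimension and at every admissible scale.

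\end{document}
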